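\documentclass[reqno]{amsart}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{enumitem}
\usepackage[hidelinks]{hyperref}

\newcommand{\N}{\mathbb{N}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\E}{\mathcal{E}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cZ}{\mathcal{Z}}
\newcommand{\vphi}{\varphi}
\newcommand{\ot}{\mathbin{\bar\otimes}}
\newcommand{\id}{\mathrm{id}}
\newcommand{\Aut}{\operatorname{Aut}}
\newcommand{\Ad}{\operatorname{Ad}}
\newcommand{\Sd}{\operatorname{Sd}}
\newcommand{\Ind}{\operatorname{Ind}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\cInn}{\overline{\operatorname{Inn}}}
\newcommand{\cOut}{\overline{\operatorname{Out}}}
\newcommand{\cT}{\overline{T}}
\newcommand{\III}{\mathrm{III}}

\newtheorem{thm}{Theorem}[section]
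\newtheorem{thmalpha}{Theorem}
\renewcommand{\thethmalpha}{\Alph{thmalpha}}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defi}[thm]{Definition}
\newtheorem{rem}[thm]{Remark}

\title{The Existence of Almost Periodic States on Factors}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Given a factor $M$ with separable predual, we show that $M\ot R$ admits an almost periodic state if and only if the modular group of $M$ is precompact modulo approximately inner automorphisms. Connes' invariant $\Sd(M\ot R)$ is then the dual of the resulting compact group. This criterion, previously known for full $M$, decides which McDuff factors have a discrete decomposition. Without any stabilization, we show that a modular automorphism $\sigma_t$ is approximately inner if and only if $t$ annihilates $\Sd(M)$. In particular, one such $t\neq0$ forces $M$ to have an almost periodic state. Moreover, a type $\III_1$ factor is the crossed product of a semifinite algebra by a single automorphism exactly when all its modular automorphisms are approximately inner. As an application, we show that almost periodicity passes neither to subfactors nor to extensions of index two.
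\end{abstract}

\maketitle

\section*{Introduction}

Almost periodic weights, those whose modular operator is diagonalizable, go back to Connes \cite{Con72,Con74}. A type $\III$ factor that has one is the crossed product of a semifinite algebra by a countable subgroup of $\R_+$, and this \emph{discrete decomposition} opens it to tracial methods. Factors of type $\III_\lambda$ with $0\le\lambda<1$ always have almost periodic states, and are even crossed products of semifinite algebras by $\Z$ \cite{Con73}. Some type $\III_1$ factors have none \cite[Corollary 5.3]{Con74}, so results about these factors often take almost periodicity as a hypothesis. A recent instance is the dimension theory of Garcia Guinto, Lorentz, and Nelson \cite{GLN24}, whose two main theorems concern almost periodic weights that are \emph{extremal} (that is, the centralizer is a factor). Houdayer and Marrakchi have since shown that a type $\III_1$ factor with an almost periodic weight has an extremal one \cite[Theorem D]{HM26}. This leaves the underlying question: which factors have an almost periodic weight at all? Closely tied to it is the problem of computing Connes' invariant $\Sd(M)$, the intersection of the point spectra $\Sd(\vphi)$ of the modular operators of all such weights.

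For \emph{full} factors, where the inner automorphisms form a closed subgroup, the answer is known. Connes' examples rest on the observation that an almost periodic weight forces the modular group to be precompact in $\operatorname{Out}(M)$. Marrakchi \cite{Mar25} showed that the converse holds precisely when a $3$-cohomology class vanishes, and that this class can be non-zero. From his realization of these classes he also deduced that, for full $M$, precompactness is equivalent to the existence of an almost periodic state on $M\ot R$, where $R$ is the hyperfinite $\mathrm{II}_1$ factor. For non-full type $\III_1$ factors the group $\operatorname{Out}(M)$ is not Hausdorff, and we know of no earlier general criterion.

In this article we treat arbitrary factors with separable predual. We work in the Polish group $\cOut(M):=\Aut(M)/\cInn(M)$ of automorphisms modulo approximately inner ones. Let $K(M)$ be the closure of the modular group in $\cOut(M)$. The continuous characters of $K(M)$ restrict to characters $t\mapsto\lambda^{it}$ of $\R$, and so they form a subgroup $\Lambda(M)\le\R_+$. Below, $c(M)$ is the continuous core and $\langle\,\cdot\,,e_\psi\rangle$ is the basic construction over the centralizer of $\psi$.

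\begin{thmalpha}[{Theorem~\ref{thm:stable}}]\label{A}
For a factor $M$ with separable predual, the following are equivalent:
\begin{enumerate}[label=(\roman*)]
\item $K(M)$ is compact;
\item $M\ot R$ admits an almost periodic state;
\item $M\ot F$ admits an almost periodic weight for some finite factor $F$ with separable predual.
\end{enumerate}
In this case $\Sd(M\ot R)=\Lambda(M)$, and for every countable dense subgroup $\Gamma\le\R_+$ containing $\Lambda(M)$ there is an almost periodic state $\psi$ on $M\ot R$ with $\Sd(\psi)\subset\Gamma$. If $M$ is type $\III_1$, then $\psi$ can be chosen extremal, with $\Sd(\psi)=\Gamma$ and $\langle M\ot R,e_\psi\rangle\cong c(M)$.
\end{thmalpha}

For McDuff factors, that is when $M\cong M\ot R$, this answers both questions above. The proof takes the crossed product of $M\ot L^\infty(X)$ by the tensor product of a modular automorphism with a rotation of a compact group $X$. This algebra is almost periodic for \emph{every} $M$. When $K(M)$ is compact and $X$ is well chosen, the cohomology lemma for hyperfinite equivalence relations identifies it with $M\ot R$.

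Marrakchi's example shows that $R$ cannot be removed from Theorem~\ref{A}. We can nevertheless remove it whenever the closed subgroup
\[
\cT(M):=\{t\in\R\colon \sigma_t^\vphi\text{ is approximately inner}\}
\]
is non-zero. This leads to a duality valid for all factors. As usual, $\Sd(M):=\R_+$ when $M$ has no almost periodic weight.

\begin{thmalpha}[{Theorem~\ref{thm:duality}}]\label{B}
For every factor $M$ with separable predual,
\[
\cT(M)=\{t\in\R\colon \lambda^{it}=1\text{ for all }\lambda\in\Sd(M)\}.
\]
If $\cT(M)\neq\{0\}$, then $M$ admits an almost periodic state and $\Sd(M)$ is the annihilator of $\cT(M)$.
\end{thmalpha}

This is an approximate counterpart of Connes' theorem that an inner modular automorphism produces a periodic weight \cite{Con73}. Its proof also identifies the type $\III_1$ factors that decompose in the same way as all the other type $\III$ factors.

\begin{thmalpha}[{Theorem~\ref{thm:Z}}]\label{C}
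For a type $\III_1$ factor $M$ with separable predual, the following are equivalent:
\begin{enumerate}[label=(\roman*)]
\item every modular automorphism of $M$ is approximately inner;
\item $\Sd(M)=\{1\}$;
\item for some faithful normal state $\psi$, $M$ is generated by an increasing sequence of finite von Neumann subalgebras with $\psi$-preserving conditional expectations;
\item $M\cong N\rtimes\Z$ for a semifinite von Neumann algebra $N$.
\end{enumerate}
\end{thmalpha}

Property (ii) was known for type $\III_0$ factors and hyperfinite factors \cite{Con74}. Property (iii) is what Haagerup's reduction theorem \cite{HJX10} achieves after enlarging $M$, so Theorem~\ref{C} says when no enlargement is needed.

As an application, we consider subfactors. The bounds between index and dimension in \cite[Theorem B]{GLN24} become an equality after tensoring with $R$, for any inclusion of type $\III_1$ factors with a compatible almost periodic state (see Corollary~\ref{cor:index}). On the other hand, finite index does not transfer almost periodicity from one factor to the other. Here $R_\infty$ is the injective type $\III_1$ factor.

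\begin{thmalpha}[{Theorem~\ref{thm:examples}}]\label{D}
\leavevmode
\begin{enumerate}[label=(\alph*)]
\item There are index two inclusions $N\subset M\subset M_1$ of type $\III_1$ factors such that $N$ and $M_1$ admit almost periodic states, while neither $M$ nor $M\ot R$ admits an almost periodic weight.
\item There is a factor $M$ such that $M\ot R_\infty$ admits an almost periodic state and $M\ot R$ does not.
\end{enumerate}
\end{thmalpha}

By part (b), the finiteness of $F$ cannot be dropped from Theorem~\ref{A}, although it can be when $M$ is full \cite{Mar25}. One case of the existence question is left open: if $M$ is neither full nor McDuff, $K(M)$ is compact, and $\cT(M)=\{0\}$, then we obtain an almost periodic state only on $M\ot R$.

The article is arranged as follows. Section~\ref{sec:prelim} collects background on automorphisms, weights, and equivalence relations. In Section~\ref{sec:K} we study $K(M)$ and prove Theorem~\ref{A}. Theorems~\ref{B} and \ref{C} are proved in Section~\ref{sec:approx}, and Section~\ref{sec:subfactors} contains the applications to subfactors.

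\section{Preliminaries}\label{sec:prelim}

All von Neumann algebras other than ultrapowers have separable predual. States are faithful and normal, and weights are faithful, normal, and semifinite. We pair $\R$ with the multiplicative group $\R_+$ by $(t\mid\lambda)=\lambda^{it}$ and write $\perp$ for annihilators. Our general reference is \cite{Tak03}.

\subsection{Automorphisms}\label{sec:aut}

We represent $M$ in standard form on $L^2(M)$, with right action $\xi a=Ja^*J\xi$. For a state $\vphi$ we write $\xi_\vphi$ for its vector in the positive cone, $\|x\|_\vphi=\|x\xi_\vphi\|$, and $M^\vphi$ for its centralizer. The group $\Aut(M)$ is Polish in the $u$-topology, which is the topology of strong convergence of the canonical implementing unitaries $U_\theta$. One has $U_{\Ad u}=uJuJ$ and $U_{\sigma_t^\vphi}=\Delta_\vphi^{it}$. For automorphisms preserving a common state, convergence amounts to $*$-strong convergence on a generating set.

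Let $\cInn(M)$ be the closure of the inner automorphisms. The quotient $\cOut(M)$ is Polish, and $\theta_n\to1$ in $\cOut(M)$ if and only if $\Ad(u_n)\circ\theta_n\to\id$ for some unitaries $u_n\in M$.

The faithful states are a $G_\delta$ subset of the normal state space, so they form a Polish space in the norm topology. On this space $\vphi\mapsto\sigma_t^\vphi$ is continuous for each $t$ (see \cite[Section IX.1]{Tak03}). For self-adjoint $h\in M^\vphi$, the state $\vphi_h:=\vphi(e^h\,\cdot\,)/\vphi(e^h)$ satisfies
\begin{equation}\label{eqn:perturb}
\sigma_t^{\vphi_h}=\Ad(e^{ith})\circ\sigma_t^\vphi\qquad\text{and}\qquad \log\Delta_{\vphi_h}=\log\Delta_\vphi+h-JhJ.
\end{equation}

\subsection{Almost periodic weights}\label{sec:ap}

For a subgroup $\Gamma\le\R_+$, a weight $\vphi$ is \emph{$\Gamma$-almost periodic} if $\Delta_\vphi$ is diagonalizable and its point spectrum $\Sd(\vphi)$ lies in $\Gamma$. Suppose $\Gamma$ is countable, let $G$ be its compact dual, and let $\iota\colon\R\to G$ be the canonical homomorphism, which has dense range. Then there is a continuous action $\beta$ of $G$ on $M$ with $\beta\circ\iota=\sigma^\vphi$, whose Arveson spectrum is $\Sd(\vphi)$ \cite[Section 1]{Con74}. The Connes spectrum of $\beta$ is a subgroup contained in $\Sd(\vphi)$, and it equals the kernel of the dual action of $\Gamma$ on the center of $M\rtimes_\beta G$ (see \cite[Section XI.2]{Tak03}).

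If $\vphi$ is extremal and almost periodic, then $M$ is a factor, $\Sd(\vphi)$ is a group, and $\langle M,e_\vphi\rangle\cong M^\vphi\ot B(\ell^2(\Sd(\vphi)))$ (see \cite[Section 2.4]{GLN24}). If in addition $\Sd(\vphi)$ is dense, then $M$ is type $\III_1$.

We will use that every countable subgroup $\Lambda\le\R_+$ is the intersection of the countable dense subgroups containing it. Indeed, to avoid a given $\lambda\notin\Lambda$, adjoin two generators whose logarithms are linearly independent modulo the $\Q$-span of $\log\Lambda$ and $\log\lambda$.

\subsection{Asymptotic centralizers}

Let $\vphi$ be a state on $M$ and $\omega$ a free ultrafilter on $\N$. The bounded sequences $(x_k)$ in $M$ with $\lim_\omega\|x_k\xi_\vphi-\xi_\vphi x_k\|=0$, modulo those tending $*$-strongly to zero along $\omega$, form a finite von Neumann algebra $M_{\vphi,\omega}$ containing $M^\vphi$. It is the centralizer of the ultrapower state in the Ocneanu ultrapower (see \cite{AH14}). If $x=(x_k)\in M_{\vphi,\omega}$, then
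\[
\lim_\omega\|x_k\vphi-\vphi x_k\|=0\qquad\text{and}\qquad \lim_\omega\|x_k\eta\|\le\|x\|\|\eta\|\quad(\eta\in L^2(M)).
\]
Applying functional calculus to self-adjoint lifts shows that unitaries lift to sequences of unitaries. In the same way, a finite partition in $M_{\vphi,\omega}$ of a projection $p\in M^\vphi$ lifts to a sequence of partitions of $p$ in $M$.

\subsection{Hyperfinite equivalence relations}\label{sec:hyperfinite}

Measure spaces are standard, and we discard null sets freely. An equivalence relation is \emph{hyperfinite} if it is an increasing union of Borel equivalence relations with finite classes. Orbit relations of non-singular actions of countable abelian groups are hyperfinite, and every hyperfinite relation is the orbit relation of a single transformation (see \cite{CFW81}). We need two standard consequences of hyperfiniteness.

\begin{lem}\label{lem:central_cocycle}
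Let $\alpha$ be an action of a countable abelian group $\Gamma$ on $N$ such that $N\rtimes\Gamma$ is a factor. Let $(c_g)_{g\in\Gamma}$ be a unitary $1$-cocycle in the center $\cZ(N)$, with $c_g=1$ whenever $g$ acts trivially on $\cZ(N)$. Then the automorphism of $N\rtimes\Gamma$ that fixes $N$ and sends each canonical unitary $u_g$ to $c_gu_g$ is approximately inner.
\end{lem}
\begin{proof}
Write $\cZ(N)=L^\infty(W)$. The action on $W$ is ergodic and $\Gamma$ is abelian, so each $g$ acts either trivially or without fixed points. Hence $c(w,g^{-1}w):=c_g(w)$ is a well-defined cocycle on the orbit relation. Write this relation as an increasing union of finite relations $\cR_n$. On $\cR_n$ we have $c(w,w')=f_n(w)\overline{f_n(w')}$ for some unitary $f_n\in L^\infty(W)$. Then $f_n\alpha_g(f_n^*)\to c_g$ almost everywhere, so $f_nu_gf_n^*\to c_gu_g$ $*$-strongly. All these automorphisms fix $N$ and preserve any state that factors through the expectation onto $N$, so we obtain convergence in $\Aut(N\rtimes\Gamma)$.
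\end{proof}

Let $S$ be a free measure preserving transformation of a probability space $X$, and put $S_*f=f\circ S^{-1}$. A Borel map $a\colon X\to\Aut(Q)$ defines an automorphism $\alpha_a$ of $Q\ot L^\infty(X)=L^\infty(X,Q)$ by
\[
[\alpha_a(y)](Sx)=a(x)(y(x)).
\]
Conjugating $\alpha_a$ by a Borel field of automorphisms $r\colon X\to\Aut(Q)$ replaces $a(x)$ with $r(Sx)a(x)r(x)^{-1}$. The next result is a case of the cohomology lemma of Bures, Connes, Krieger, and Sutherland (see \cite{Sut85}, and also \cite{GS94}). We include the short proof.

\begin{lem}\label{lem:untwist}
If $a$ takes values in $\cInn(Q)$, then $\alpha_a$ is conjugate to $\Ad(u)\circ(\id\otimes S_*)$ for some unitary $u\in Q\ot L^\infty(X)$.
\end{lem}
\begin{proof}
Fix a complete metric $d$ on $\cInn(Q)$ and a countable dense subgroup $H$ consisting of inner automorphisms. Let $c$ be the cocycle on the orbit relation of $S$ with $c(Sx,x)=a(x)$. Write this relation as an increasing union of finite relations $\cR_n$, with $\cR_0$ trivial. Using a Borel linear order on $X$, call the least point of each class its base point.

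We construct Borel maps $r_n\colon X\to\cInn(Q)$, starting with $r_0=\id$, such that $c_n(x,y):=r_n(x)c(x,y)r_n(y)^{-1}$ lies in $H$ for $(x,y)\in\cR_n$. Suppose $r_n$ is given. Let $b$ be the base point of an $\cR_n$-class, and let $b'$ be the base point of its $\cR_{n+1}$-class. For $x$ in the $\cR_n$-class of $b$, put
\[
r_{n+1}(x):=c_n(x,b)\,k(b)\,c_n(b,x)\,r_n(x).
\]
Here $k(b)$ is chosen in the dense set $Hc_n(b,b')^{-1}$, so close to $\id$ that $d(r_{n+1}(x),r_n(x))<2^{-n}$ for these finitely many $x$. Taking the first suitable element in an enumeration of $H$ makes $k$ Borel. Then $c_{n+1}=c_n$ on $\cR_n$. Since $k(b')\in H$, we also have $c_{n+1}(b,b')=k(b)c_n(b,b')k(b')^{-1}\in H$. Thus $c_{n+1}$ is $H$-valued on $\cR_{n+1}$.

The limit $r=\lim r_n$ satisfies $r(Sx)a(x)r(x)^{-1}\in H$. As $H$ is countable, this equals $\Ad(u(Sx))$ for a Borel field of unitaries $u$.
\end{proof}

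\section{The Modular Group Modulo Approximately Inner Automorphisms}\label{sec:K}

\subsection{Definitions and general properties}

By Connes' cocycle theorem, the class $\bar\sigma_t\in\cOut(M)$ of $\sigma_t^\vphi$ does not depend on the weight $\vphi$.

\begin{defi}
For a factor $M$, let $K(M)$ be the closure of $\bar\sigma(\R)$ in $\cOut(M)$ and let $\cT(M):=\ker\bar\sigma$. Let $\Lambda(M)$ be the group of $\lambda\in\R_+$ for which $\bar\sigma_t\mapsto\lambda^{it}$ defines a continuous character of $K(M)$.$\hfill\blacksquare$
\end{defi}

When $K(M)$ is compact, $\Lambda(M)$ is its dual group. In particular $\Lambda(M)$ is then countable and $\cT(M)=\Lambda(M)^\perp$.

\begin{prop}\label{prop:necessary}
If a factor $M$ admits an almost periodic weight, then $K(M)$ is compact and $\Lambda(M)\subset\Sd(M)$.
\end{prop}
\begin{proof}
If $M$ is semifinite then $K(M)$ is trivial, so assume $M$ is type $\III$. Let $\vphi$ be an almost periodic weight, let $\Gamma$ be the group generated by $\Sd(\vphi)$, and let $G$ and $\beta$ be as in Section~\ref{sec:ap}. Then $\beta$ induces a continuous homomorphism $\pi\colon G\to\cOut(M)$ with $\pi\circ\iota=\bar\sigma$. Hence $K(M)=\pi(G)$ is compact, and $\Lambda(M)$ is the annihilator of $\ker\pi$ in $\Gamma$.

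Let $\Gamma_0\subset\Sd(\vphi)$ be the Connes spectrum of $\beta$, and suppose $s\in G$ annihilates $\Gamma_0$. Put $N:=M\rtimes_\beta G$. Takesaki duality identifies $N\rtimes\Gamma$ with the factor $M\ot B(L^2(G))$, and it identifies the bidual automorphism at $s$ with $\beta_s\otimes\id$ up to an inner automorphism. Since $\Gamma_0$ is the kernel of the action of $\Gamma$ on $\cZ(N)$, Lemma~\ref{lem:central_cocycle} shows that $\beta_s\otimes\id$ is approximately inner.

Choose isometries $v_i\in M$ with $\sum v_iv_i^*=1$, indexed by an orthonormal basis of $L^2(G)$. The isomorphism $M\ot B(L^2(G))\to M$ given by $(x_{ij})\mapsto\sum v_ix_{ij}v_j^*$ carries $\beta_s\otimes\id$ to $\Ad(\sum v_i\beta_s(v_i)^*)\circ\beta_s$. Therefore $s\in\ker\pi$. Taking annihilators gives $\Lambda(M)\subset\Gamma_0\subset\Sd(\vphi)$, and $\vphi$ was arbitrary.
\end{proof}

Next we show that tracial tensor factors do not affect $K(M)$. For this we use a theorem of Haagerup \cite[Theorem 2.3]{Haa89}: for all $m\in\N$ and $\epsilon>0$ there is $\delta>0$ with the following property. If $\xi_1,\dots,\xi_m,\eta_1,\dots,\eta_m$ are unit vectors in a normal Hilbert $M$-bimodule, and $(a_j)$ is a family in $M$ with
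\[
\sum_j a_j^*a_j=\sum_j a_ja_j^*=1\qquad\text{and}\qquad \sum_j\|a_j\xi_k-\eta_ka_j\|^2<\delta\quad(1\le k\le m),
\]
then some unitary $u\in M$ satisfies $\|u\xi_k-\eta_ku\|<\epsilon$ for all $k$.

\begin{prop}\label{prop:cancel}
Let $M$ be a factor and $F$ a finite factor. Then $\theta\mapsto\theta\otimes\id$ induces an isomorphism $K(M)\cong K(M\ot F)$ of topological groups, and $\Lambda(M)=\Lambda(M\ot F)$.
\end{prop}
\begin{proof}
The induced homomorphism $\cOut(M)\to\cOut(M\ot F)$ is continuous and matches the two modular groups. Suppose $\Ad(w_n)\circ(\theta_n\otimes\id)\to\id$ for some $\theta_n\in\Aut(M)$ and unitaries $w_n\in M\ot F$. Let $(b_j)\subset F$ be an orthonormal basis of $L^2(F,\tau)$ and put $a_{n,j}:=(\id\otimes\tau)((1\otimes b_j^*)w_n)$. For $\eta\in L^2(M)$ we have
\[
w_n(\eta\otimes1)=\sum_j a_{n,j}\eta\otimes b_j\qquad\text{and}\qquad(\eta\otimes1)w_n=\sum_j\eta a_{n,j}\otimes b_j.
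\]
Taking norms gives $\sum_j a_{n,j}^*a_{n,j}=\sum_ja_{n,j}a_{n,j}^*=1$. Moreover,
\[
\sum_j\|a_{n,j}U_{\theta_n}\eta-\eta a_{n,j}\|^2=\|w_n(U_{\theta_n}\eta\otimes1)-(\eta\otimes1)w_n\|^2\longrightarrow0.
\]
Haagerup's theorem and a diagonal argument give unitaries $u_n\in M$ with $\|u_nU_{\theta_n}\eta-\eta u_n\|\to0$ for all $\eta$. That is, $\theta_n\to1$ in $\cOut(M)$. So $\cOut(M)\to\cOut(M\ot F)$ is a topological embedding. Its range is a Polish subgroup and hence closed, and both claims follow.
\end{proof}

\subsection{Twisting by a transformation}\label{sec:twist}

Let $\vphi$ be a state on $M$, let $T>0$, and let $S$ be a free ergodic measure preserving transformation of a probability space $(X,\mu)$. Define
\[
M_X:=(M\ot L^\infty(X))\rtimes\Z,
\]
where the canonical unitary $U$ implements $\sigma_T^\vphi\otimes S_*$. Let $\Phi$ be the state dual to $\vphi\otimes\mu$. Its modular group extends $\sigma^\vphi$ and fixes $L^\infty(X)$ and $U$. As in Haagerup's reduction \cite{HJX10}, we perturb $\Phi$ by a logarithm of $U$. Choose a bounded self-adjoint $h\in W^*(U)$ with $e^{iTh}=U^*$, and put $\Psi:=\Phi_h$. By (\ref{eqn:perturb}),
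\begin{equation}\label{eqn:Psi}
\sigma_T^\Psi(xfU^m)=x(f\circ S)U^m\qquad x\in M,\ f\in L^\infty(X),\ m\in\Z.
\end{equation}

\begin{lem}\label{lem:twist}
Suppose $S$ has discrete spectrum, and let $\Gamma$ be the countable group of $\lambda\in\R_+$ such that $\lambda^{iT}$ is an eigenvalue of $S$. Then $\Psi$ is $\Gamma$-almost periodic. If $M$ is a type $\III_1$ factor, then $\Psi$ is extremal, $\Sd(\Psi)=\Gamma$, and $\langle M_X,e_\Psi\rangle\cong c(M)$.
\end{lem}
\begin{proof}
The vectors $xfU^m\xi_\Psi$, with $f$ an eigenfunction of $S$, are total. So by (\ref{eqn:Psi}), $\Delta_\Psi^{iT}$ is diagonalizable and has the same eigenvalues as $S$. The spectral measure of $\Delta_\Psi$ is therefore concentrated on the countable set $\Gamma$, which proves the first claim.

Now let $M$ be a type $\III_1$ factor. By (\ref{eqn:Psi}) and ergodicity, the fixed point algebra of $\sigma^\Psi_T$ is $Q:=W^*(M,U)=M\rtimes_{\sigma_T^\vphi}\Z$. We compute $c(Q)$ in two ways. Using $\Phi$, it is $M\rtimes(\Z\times\R)$, where $(m,t)$ acts by $\sigma^\vphi_{mT+t}$. Splitting off the subgroup generated by $(-1,T)$, which acts trivially, gives
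\begin{equation}\label{eqn:core}
c(Q)\cong c(M)\ot L(\Z).
\end{equation}
Here $L(\Z)$ is generated by $U^*\lambda^\Phi(T)=\lambda^\Psi(T)$, where $\lambda^\Phi$ and $\lambda^\Psi$ are the canonical unitary groups in $c(Q)$. On the other hand, $\sigma^\Psi$ has period $T$ on $Q$. Writing $L^\infty(\R)=\ell^\infty(\frac{2\pi}{T}\Z)\ot L^\infty([0,\frac{2\pi}{T}))$ after a Fourier transform gives
\[
c(Q)\cong (Q\rtimes_{\sigma^\Psi}\R/T\Z)\ot L(\Z),
\]
with $L(\Z)$ again generated by $\lambda^\Psi(T)$ (compare \cite[Section 5]{HS90}). Since $c(M)$ is a factor, this unitary generates the center of $c(Q)$. The central decomposition now yields $Q\rtimes\R/T\Z\cong c(M)$.

The centralizer of $\Psi$ is the fixed point algebra of $\R/T\Z$ in $Q$, and so it is isomorphic to a corner of $c(M)$. Hence $\Psi$ is extremal and $\Sd(\Psi)$ is a group. The action of $\R/T\Z$ has full Connes spectrum because its crossed product is a factor, so $e^{2\pi/T}\in\Sd(\Psi)$. As $\Sd(\Psi)^{iT}=\Gamma^{iT}$, we obtain $\Sd(\Psi)=\Gamma$. Finally, $\langle M_X,e_\Psi\rangle$ is the infinite amplification of the centralizer, which is isomorphic to $c(M)$.
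\end{proof}

\subsection{The existence theorem}

It remains to recognize $M_X$ when $K(M)$ is compact.

\begin{thm}[{Theorem~\ref{A}}]\label{thm:stable}
For a factor $M$, the following are equivalent:
\begin{enumerate}[label=(\roman*)]
\item $K(M)$ is compact;
\item $M\ot R$ admits an almost periodic state;
\item $M\ot F$ admits an almost periodic weight for some finite factor $F$.
\end{enumerate}
In this case $\Sd(M\ot R)=\Lambda(M)$, and $M\ot R$ admits a $\Gamma$-almost periodic state $\psi$ for every countable dense $\Gamma\le\R_+$ containing $\Lambda(M)$. If $M$ is type $\III_1$, then $\psi$ can be chosen extremal, with $\Sd(\psi)=\Gamma$ and $\langle M\ot R,e_\psi\rangle\cong c(M)$.
\end{thm}
\begin{proof}
The implication $(ii)\Rightarrow(iii)$ is trivial, and $(iii)\Rightarrow(i)$ follows from Propositions~\ref{prop:necessary} and \ref{prop:cancel}.

\medskip\noindent$(i)\Rightarrow(ii)$: Let $\Gamma\supset\Lambda(M)$ be countable and dense, with dual group $G$. The transpose of the inclusion $\Lambda(M)\subset\Gamma$ is a continuous homomorphism $\pi\colon G\to K(M)$ with $\pi\circ\iota=\bar\sigma$. Choose $T>0$ with $e^{2\pi/T}\in\Gamma$. Let $X$ be the closure of $\iota(T\Z)$ in $G$, with its Haar measure, and let $S$ be translation by $\iota(T)$. Then $S$ is ergodic with discrete spectrum, and its group of eigenvalues is $\Gamma^{iT}$. This group is infinite, so $S$ is free and $L^\infty(X)\rtimes\Z\cong R$. By the choice of $T$, the group in Lemma~\ref{lem:twist} is our $\Gamma$.

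Fix a state $\vphi$ on $M$. The quotient map $\Aut(M)\to\cOut(M)$ has a Borel section \cite[Theorem 12.17]{Kec95}, so $\pi|_X$ lifts to a Borel map $s\colon X\to\Aut(M)$. Since $\pi(Sx)=\bar\sigma_T\pi(x)$, we have
\[
a(x):=s(Sx)^{-1}\circ\sigma_T^\vphi\circ s(x)\in\cInn(M).
\]
The field $x\mapsto s(x)^{-1}$ conjugates $\sigma_T^\vphi\otimes S_*$ to $\alpha_a$. By Lemma~\ref{lem:untwist}, $\alpha_a$ is conjugate to an inner perturbation of $\id\otimes S_*$. Consequently
\[
M_X\cong(M\ot L^\infty(X))\rtimes_{\id\otimes S_*}\Z\cong M\ot R,
\]
and Lemma~\ref{lem:twist} provides a state $\psi$ with all the stated properties.

\medskip
Intersecting over $\Gamma$ gives $\Sd(M\ot R)\subset\Lambda(M)$. The reverse inclusion follows from Propositions~\ref{prop:necessary} and \ref{prop:cancel}.
\end{proof}

\begin{rem}
Let $M$ be a McDuff type $\III_1$ factor with $K(M)$ compact. The theorem shows that the point spectra of its extremal almost periodic states are exactly the countable dense subgroups of $\R_+$ containing $\Sd(M)$. For the states $\psi$ constructed above, the $(M,\psi)$-modules of \cite{GLN24} are the modules over $c(M)$. By \cite[Section 2.3]{GLN24}, their dimension is then computed by a trace on $c(M)$, and so up to scaling it is the same for all $\Gamma$.$\hfill\blacksquare$
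\end{rem}

\section{Approximately Inner Modular Automorphisms}\label{sec:approx}

In this section we construct almost periodic states on $M$ itself. We first choose a state for which the approximating unitaries commute with each other and with the state. We then round their logarithms.

\begin{lem}\label{lem:abelian}
Let $M$ be a factor and let $D\subset\cT(M)$ be countable and non-empty. There are a state $\vphi$ and an abelian von Neumann subalgebra $A\subset M^\vphi$ such that, for each $t\in D$, $\sigma_t^\vphi$ is a limit of automorphisms $\Ad(u)$ with $u\in A$ unitary.
\end{lem}
\begin{proof}
Suppose we are given a state $\psi$, a unital finite dimensional abelian subalgebra $B\subset M^\psi$, and $t\in D$. We claim that there are a state $\psi'$, a finite dimensional abelian algebra $B'$ with $B\subset B'\subset M^{\psi'}$, and a unitary $v\in B'$, such that $\psi'$ is as close as we like to $\psi$ and $\Ad(v)$ is as close as we like to $\sigma_t^\psi$.

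Choose unitaries $w_k\in M$ with $\Ad(w_k)\to\sigma_t^\psi$. As $\sigma_t^\psi$ preserves $\psi$ and fixes $B$, the sequence $(w_k)$ defines a unitary $w\in M_{\psi,\omega}$ commuting with $B$. Given $\epsilon>0$, choose a unitary $w'\in W^*(w)$ with finite spectrum and $\|w-w'\|<\epsilon$. Let $e_1,\dots,e_m$ be the minimal projections of the abelian algebra generated by $B$ and $w'$, and write $w'=\sum_i\zeta_ie_i$. Lift the $e_i$ to partitions of unity $(e_{i,k})_{i\le m}$ in $M$ that refine the minimal projections of $B$. Put
\[
v_k:=\sum_i\zeta_ie_{i,k}\qquad\text{and}\qquad\psi_k:=\sum_i\psi(e_{i,k}\,\cdot\,e_{i,k}).
\]
Each $\psi_k$ is a faithful state whose centralizer contains the $e_{i,k}$, and $\|\psi_k-\psi\|\le\sum_i\|e_{i,k}\psi-\psi e_{i,k}\|\to0$ along $\omega$. Since $M$ commutes with $JMJ$, for $\eta\in L^2(M)$ we also have
\[
\lim_\omega\|(v_kJv_kJ-w_kJw_kJ)\eta\|\le\lim_\omega\big(\|(v_k-w_k)\eta\|+\|(v_k-w_k)J\eta\|\big)\le2\epsilon\|\eta\|.
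\]
A small $\epsilon$ and a suitable $k$ prove the claim.

Let $(t_n)$ be a sequence in $D$ taking each value infinitely often. Fix complete compatible metrics on the space of faithful states and on $\Aut(M)$, both denoted $d$. Starting from any state $\vphi_0$ and $A_0=\C$, the claim produces states $\vphi_n$, increasing finite dimensional abelian algebras $A_n\subset M^{\vphi_n}$, and unitaries $u_n\in A_n$ with
\[
d(\vphi_n,\vphi_{n-1})<2^{-n}\qquad\text{and}\qquad d(\Ad(u_n),\sigma_{t_n}^{\vphi_{n-1}})<2^{-n}.
\]
Then $\vphi_n$ converges in norm to a faithful state $\vphi$. Since $A_m\subset M^{\vphi_n}$ for all $n\ge m$, the abelian algebra $A:=(\bigcup_m A_m)''$ lies in $M^\vphi$. For $t\in D$ we have $\sigma_t^{\vphi_{n-1}}\to\sigma_t^\vphi$, so $\Ad(u_n)\to\sigma_t^\vphi$ along the indices with $t_n=t$.
\end{proof}

Assume now that $\cT(M)\neq\{0\}$. This group is closed, so there are two cases.
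\begin{itemize}
\item If $\cT(M)=T\Z$ with $T>0$, put $D:=\{T\}$, $\ell:=2\pi/T$, and $L:=\ell\Z$.
\item If $\cT(M)=\R$, put $D:=\{1/m\colon m\geq1\}$, $\ell:=1$, and $L:=\{0\}$.
\end{itemize}
In both cases $L=\log(\cT(M)^\perp)$. Let $\vphi$ and $A$ be given by Lemma~\ref{lem:abelian}. Then $A$, $JAJ$, and the unitaries $\Delta_\vphi^{it}$ generate an abelian von Neumann algebra on $L^2(M)$, which we write as $L^\infty(Z,\nu)$ with $\nu$ a probability measure. We regard $\delta:=\log\Delta_\vphi$ as a real function on $Z$. For self-adjoint $a\in A$ we likewise have real functions $a$, $JaJ$, and
\[
\partial a:=a-JaJ.
\]
Note that $Jq(a)J=q(JaJ)$ for real Borel functions $q$, and that $U_{\Ad(e^{ia})}=e^{i\partial a}$. Thus for $t\in D$, Lemma~\ref{lem:abelian} says that $e^{it\delta}$ is a limit in measure of functions $e^{i\partial a}$.

The next two proofs average over the position of a cut, in the spirit of Connes' use of joint distributions in \cite{Con76}.

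\begin{lem}\label{lem:coboundary}
There are self-adjoint $a_n\in A$ with $\dist(\delta-\partial a_n,L)\to0$ in measure.
\end{lem}
\begin{proof}
If $\cT(M)=T\Z$, take $a_n$ with $e^{iT\partial a_n}\to e^{iT\delta}$. Suppose $\cT(M)=\R$ and let $0<\epsilon<1$. Choose first a small $t\in D$, and then a self-adjoint $b\in A$, so that
\[
|t\delta|\le\epsilon\qquad\text{and}\qquad\dist(t\delta-\partial b,2\pi\Z)\le t\epsilon
\]
on a set $Z'$ of measure at least $1-2\epsilon$. For $r\in[0,2\pi)$, let $b_r\in A$ be the reduction of $b$ modulo $2\pi$ into $[r,r+2\pi)$. At a point of $Z'$, the values of $b$ and $JbJ$ are joined in $\R/2\pi\Z$ by an arc of length at most $2\epsilon$. At that point $|\partial b_r|\le2\epsilon$ unless $r$ lies on this arc. By Fubini's theorem there is an $r$ such that $|\partial b_r|\le2\epsilon$ on a subset of $Z'$ of measure at least $1-3\epsilon$. On this subset $|t\delta-\partial b_r|\le3\epsilon<\pi$, and hence $|t\delta-\partial b_r|\le t\epsilon$. So $a:=b_r/t$ satisfies $\nu(|\delta-\partial a|>\epsilon)\le3\epsilon$.
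\end{proof}

\begin{prop}\label{prop:rounding}
Let $\Gamma\le\R_+$ be a countable dense subgroup containing $\cT(M)^\perp$. There are self-adjoint elements $h,g_1,g_2,\ldots\in A$, each $g_n$ having finite spectrum contained in $\log\Gamma$, such that at almost every point of $Z$ one has
\begin{equation}\label{eqn:rounding}
\partial g_n\in L\qquad\text{and}\qquad\delta+\partial h-\sum_{m=1}^n\partial g_m\in L\qquad\text{for all large }n.
\end{equation}
In particular, $\vphi_h$ is $\Gamma$-almost periodic.
\end{prop}
\begin{proof}
Passing to a subsequence in Lemma~\ref{lem:coboundary}, we may assume
\[
\nu\big(\dist(\delta-\partial a_n,L)>4^{-n-2}\big)\le2^{-n-2}\qquad n\ge1.
\]
Then $\partial a_n\to\delta$ in $\R/L$ almost everywhere. Put $b_1:=a_1$ and $b_n:=a_n-a_{n-1}$ for $n\geq2$, so that $\nu(\dist(\partial b_n,L)>4^{-n})\le2^{-n}$ for $n\ge2$.

For $r\in[0,2^{-n}\ell)$, divide $\R$ into the cells $r+2^{-n}\ell\,[j,j+1)$, $j\in\Z$. Translation by $L$ permutes these cells, so they induce a partition of $\R/L$. Two points of $\R/L$ at distance at most $4^{-n}$ are separated by this partition for at most a proportion $2^{-n}/\ell$ of the values of $r$. By Fubini's theorem, for $n\ge2$ we can fix $r=r_n$ so that $b_n$ and $Jb_nJ$ lie in the same cell modulo $L$ outside a set of measure at most $2^{-n}(1+1/\ell)$. Put $r_1:=0$.

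As $\log\Gamma$ is dense and contains $L$, there is a function $q_n\colon\R\to\log\Gamma$ that maps each cell to a single point of that cell and commutes with translation by $L$. Put $g_n:=q_n(b_n)$. This element has finite spectrum because $b_n$ is bounded, and $\|g_n-b_n\|\le2^{-n}\ell$. Hence
\[
h:=\sum_{n=1}^\infty(g_n-b_n)
\]
converges in norm. By the Borel--Cantelli lemma, almost everywhere we have $\partial g_n\in L$ for all large $n$. The sums
\[
\sum_{m\le n}\partial g_m=\partial a_n+\sum_{m\le n}\partial(g_m-b_m)
\]
are therefore eventually constant in $\R/L$, and they converge there to $\delta+\partial h$. This proves (\ref{eqn:rounding}). By (\ref{eqn:perturb}), $\log\Delta_{\vphi_h}=\delta+\partial h$, and this function takes values in the countable set $\log\Gamma$.
\end{proof}

\begin{thm}[{Theorem~\ref{B}}]\label{thm:duality}
For every factor $M$ one has $\cT(M)=\Sd(M)^\perp$. If $\cT(M)\ne\{0\}$, then $\Sd(M)=\cT(M)^\perp$, and $M$ admits a $\Gamma$-almost periodic state for every countable dense $\Gamma\le\R_+$ containing this group.
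\end{thm}
\begin{proof}
Suppose $\cT(M)\ne\{0\}$. Proposition~\ref{prop:rounding} provides the states, and intersecting over $\Gamma$ gives $\Sd(M)\subset\cT(M)^\perp$. The group $\R/\cT(M)$ is compact, so it is isomorphic to $K(M)$ and $\Lambda(M)=\cT(M)^\perp$. Proposition~\ref{prop:necessary} now gives $\Sd(M)=\cT(M)^\perp$. As $\cT(M)$ is closed, it equals $\Sd(M)^\perp$.

Suppose $\cT(M)=\{0\}$. If $M$ has no almost periodic weight, then $\Sd(M)^\perp=\R_+^\perp=\{0\}$. Otherwise Proposition~\ref{prop:necessary} gives $\Sd(M)^\perp\subset\Lambda(M)^\perp=\cT(M)=\{0\}$.
\end{proof}

When $L=\{0\}$, the elements $g_n$ also determine the structure of $M$.

\begin{thm}[{Theorem~\ref{C}}]\label{thm:Z}
For a factor $M$, the following are equivalent:
\begin{enumerate}[label=(\roman*)]
\item $\cT(M)=\R$;
\item $\Sd(M)=\{1\}$;
\item for some state $\psi$, $M$ is generated by an increasing sequence of finite von Neumann subalgebras $M_n$ with $\psi$-preserving conditional expectations.
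\end{enumerate}
If $M$ is type $\III_1$, then they are also equivalent to:
\begin{enumerate}[label=(\roman*),start=4]
\item $M\cong N\rtimes\Z$ for a semifinite von Neumann algebra $N$.
\end{enumerate}
\end{thm}
\begin{proof}
$(i)\Leftrightarrow(ii)$: This is contained in Theorem~\ref{thm:duality}.

\medskip\noindent$(iii)\Rightarrow(i)$: On $M_n$ we have $\sigma_t^\psi=\Ad(d_n^{it})$, where $d_n$ is the density of $\psi|_{M_n}$ with respect to a trace. Since $d_n^{it}\in M^\psi$, it follows that $\Ad(d_n^{it})\to\sigma_t^\psi$.

\medskip\noindent$(i)\Rightarrow(iii)$: Apply Proposition~\ref{prop:rounding} with any countable dense $\Gamma$, and put $\psi:=\vphi_h$. Then $A\subset M^\psi$. For $n\ge0$ let
\[
M_n:=\{g_m\colon m>n\}'\cap M.
\]
These algebras increase and are invariant under $\sigma^\psi$, so they admit $\psi$-preserving conditional expectations. Let $p_n\in L^\infty(Z)$ be the indicator function of the set where $\partial g_m=0$ for all $m>n$. It is the projection onto the vectors fixed by $uJuJ$ for all unitaries $u\in W^*(g_m\colon m>n)$. For $x\in M$, the vector $p_nx\xi_\psi$ lies in the closed convex hull of the vectors $uxu^*\xi_\psi$. It is therefore of the form $y\xi_\psi$ with $y\in M$, and its invariance gives $y\in M_n$. Thus $p_n$ is the projection onto $\overline{M_n\xi_\psi}$.

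By (\ref{eqn:rounding}), $p_n$ increases to $1$, so the $M_n$ generate $M$. Also by (\ref{eqn:rounding}), on the range of $p_n$ we have $\log\Delta_\psi=\partial k_n$, where $k_n:=g_1+\dots+g_n\in M_n$. Hence $\sigma_t^\psi=\Ad(e^{itk_n})$ on $M_n$, and $\psi(e^{-k_n}\,\cdot\,)$ is a faithful finite trace on $M_n$.

\medskip\noindent$(i)\Rightarrow(iv)$: Keep the above notation. Put $\widetilde M:=M\ot B(\ell^2)\cong M$, $N_n:=M_n\ot B(\ell^2)$, and $N:=N_0$. Then $N$ is semifinite and is the range of a faithful normal conditional expectation $\E$ on $\widetilde M$. It is the relative commutant of the elements $g_m\otimes1$, which lie in $\cZ(N)$. Therefore
\begin{equation}\label{eqn:relcomm}
\cZ(N)'\cap\widetilde M=N.
\end{equation}
In particular $\cZ(N_n)\subset\cZ(N)$. Write $\cZ(N)=L^\infty(W)$. Call a partial isometry $v\in\widetilde M$ \emph{admissible} if $v^*v,vv^*\in\cZ(N)$ and $vNv^*=Nvv^*$. Such a $v$ induces a non-singular partial transformation of $W$, and admissibility is preserved by products and adjoints.

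Fix $n$. Let $e_1,\dots,e_d$ be the minimal projections of $W^*(1,g_1,\dots,g_n)\otimes1$, and let $z_i$ be the central support of $e_i$ in $N_n$. Then $N=\bigoplus_ie_iN_ne_i$. The projections $e_iz_j$ and $e_jz_i$ have the same central support in $N_n$, and they are properly infinite or zero. So there is $v_{ij}\in N_n$ with $v_{ij}v_{ij}^*=e_iz_j$ and $v_{ij}^*v_{ij}=e_jz_i$. Each $v_{ij}$ is admissible, and $e_iN_ne_j=Nv_{ij}$. Let $\mathcal V$ be the set of all these partial isometries as $n$ varies. Then $N$ and $\mathcal V$ generate $\widetilde M$.

Let $\cR$ and $\cR_n$ be the equivalence relations on $W$ generated by $\mathcal V$ and $\mathcal V\cap N_n$, respectively. As $\cZ(N)=\bigoplus_i\cZ(N_n)e_i$, the factor map of $W$ corresponding to $\cZ(N_n)\subset\cZ(N)$ is at most $d$-to-one. It is constant on $\cR_n$-classes, so these classes are finite and $\cR$ is hyperfinite. The relation $\cR$ is ergodic because $\widetilde M$ is a factor. Moreover $W$ has no atoms. Indeed, a minimal projection $p\in\cZ(N)$ would satisfy $pN_np=Np$ for every $n$, making $p\widetilde Mp=Np$ semifinite. Consequently $\cR$ is the orbit relation of a free ergodic transformation $S$.

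Partition $W$ into countably many sets $W_k$, on each of which $S$ is induced by a word $v_k$ in $\mathcal V\cup\mathcal V^*$. Then $U:=\sum_kv_k1_{W_k}$ is a unitary that normalizes $N$ and induces $S$. For $v\in\mathcal V$, write $v^*v=\sum_{k\in\Z}q_k$ in $\cZ(N)$ so that $v$ induces $S^k$ on $q_k$. By (\ref{eqn:relcomm}) we have $U^{-k}vq_k\in N$, so $N$ and $U$ generate $\widetilde M$. Finally, $(f-S_*^kf)\E(U^k)=0$ for all $f\in\cZ(N)$, and freeness gives $\E(U^k)=0$ for $k\ne0$. Hence $\widetilde M\cong N\rtimes_{\Ad(U)}\Z$.

\medskip\noindent$(iv)\Rightarrow(i)$: Let $M=N\rtimes_\alpha\Z$ and let $\tau$ be a trace on $N$. The modular group of the dual weight fixes $N$ and multiplies the canonical unitaries by cocycles in $\cZ(N)$. If no power $\alpha^k$ with $k\geq1$ is trivial on $\cZ(N)$, then Lemma~\ref{lem:central_cocycle} gives (i). Suppose instead that $\alpha^k$ is trivial on $\cZ(N)$. The density of $\tau\circ\alpha^k$ with respect to $\tau$ is then $\alpha$-invariant, and so by ergodicity it is a scalar $\lambda^k$. The trace $\tau':=\sum_{j=0}^{k-1}\lambda^{-j}\tau\circ\alpha^j$ satisfies $\tau'\circ\alpha=\lambda\tau'$. Its dual weight has periodic modular group, which is impossible in type $\III_1$.
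\end{proof}

\section{Application to Subfactors}\label{sec:subfactors}

\subsection{Index and dimension}

Let $N\subset M$ be an inclusion of diffuse factors with a faithful normal conditional expectation $\E$. By \cite[Theorem B]{GLN24}, if $\vphi$ and $\vphi\circ\E$ are extremal almost periodic states with the same point spectrum, then $\Ind\E=\dim_{(N,\vphi)}L^2(M)$. Both the extremality and the equality of point spectra can be arranged by tensoring with a single state on $R$.

\begin{cor}\label{cor:index}
Let $N\overset{\E}{\subset}M$ be an inclusion of type $\III_1$ factors, and let $\vphi$ be a state on $N$ such that $\vphi\circ\E$ is almost periodic. There is a state $\rho$ on $R$ such that $\vphi\otimes\rho$ and $(\vphi\circ\E)\otimes\rho$ are extremal almost periodic states with the same point spectrum. Consequently,
\[
\Ind\E=\dim_{(N\ot R,\,\vphi\otimes\rho)}L^2(M\ot R).
\]
\end{cor}
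\begin{proof}
Let $\Gamma$ be the dense group generated by $\Sd(\vphi\circ\E)$, and let $\beta$ be the corresponding action of its dual on $M$. Choose $T$, $X$, and $S$ as in the proof of Theorem~\ref{thm:stable}. The field $x\mapsto\beta_x^{-1}$ preserves $N$ and $\vphi\circ\E$, and it conjugates $\sigma_T^{\vphi\circ\E}\otimes S_*$ to $\id\otimes S_*$. It therefore identifies $N_X\subset M_X$ with $N\ot R\subset M\ot R$, where $R=L^\infty(X)\rtimes\Z$. Since $h\in W^*(U)\subset R$, the state $\Psi$ becomes $(\vphi\circ\E)\otimes\tau_h$. Take $\rho:=\tau_h$, apply Lemma~\ref{lem:twist} to both $N$ and $M$, and use $\Ind(\E\otimes\id)=\Ind\E$.
\end{proof}

\subsection{Constructing factors without almost periodic weights}

Let $(P,\vphi)$ be the free Araki--Woods factor of the direct sum of the two-dimensional trivial representation and the regular representation of $\R$, with its free quasi-free state \cite{Shl97}. It is a type $\III_1$ factor of the form $(L(\F_2),\tau)*(P_0,\vphi_0)$, where $\Delta_{\vphi_0}$ has Lebesgue spectrum on the orthogonal complement of $\xi_{\vphi_0}$. We use two properties of $P$.
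\begin{enumerate}[label=(P\arabic*)]
\item The conjugation representation of $\F_2$ on $L^2(P)\ominus\C\xi_\vphi$ has no almost invariant vectors, and neither does any multiple of it. Indeed, $\F_2$ is not inner amenable \cite{Eff75}, and $L^2(P)\ominus\ell^2(\F_2)$ is a multiple of the coarse $L(\F_2)$-bimodule.
\item There is $a\in P$ with $\kappa:=\inf_{m\in\Z\setminus\{0\}}\|\sigma^\vphi_m(a)-a\|_\vphi>0$. By the Riemann--Lebesgue lemma, any non-zero $a\in P_0$ with $\vphi(a)=0$ will do.
\end{enumerate}

Let $B$ be a von Neumann algebra with a state $\chi$, and let $\alpha$ be a $\chi$-preserving automorphism of $B$ that is ergodic on $\cZ(B)$. Define
\[
M(\alpha):=(P\ot B)\rtimes\Z,
\]
where the canonical unitary $U$ implements $\sigma_1^\vphi\otimes(\sigma_1^\chi\circ\alpha^{-1})$. When $B=L^\infty(Y)$ and $\alpha(f)=f\circ S$, this is the algebra $P_Y$ of Section~\ref{sec:twist} with $T=1$.

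\begin{prop}\label{prop:rigidity}
The algebra $M(\alpha)$ is a factor. If $K(M(\alpha))$ is compact, then $\{\alpha^n\colon n\in\Z\}$ has compact closure in $\cOut(B)$.
\end{prop}
\begin{proof}
Write $M:=M(\alpha)$ and let $\Phi$ be the state dual to $\vphi\otimes\chi$. Let $\E_B$ and $\E_C$ be the $\Phi$-preserving conditional expectations onto $B$ and $C:=W^*(B,U)$. We claim that any bounded sequence $(w_j)$ in $M$ with $\|w_jx-xw_j\|_\Phi\to0$ for all $x\in P$ satisfies
\begin{equation}\label{eqn:gap}
\|w_j-\E_B(w_j)\|_\Phi\to0.
\end{equation}
The map $xc\,\xi_\Phi\mapsto x\xi_\vphi\otimes c\,\xi_\Phi$, for $x\in P$ and $c\in C$, identifies $L^2(M)$ with $L^2(P)\otimes L^2(C)$. The group $\F_2$ lies in $M^\Phi$ and commutes with $C$, so its conjugation action is on the first tensor factor only. By (P1), $c_j:=\E_C(w_j)$ satisfies $\|w_j-c_j\|_\Phi\to0$. Thus $w_j-c_j\to0$ strongly, and so $\|c_ja-ac_j\|_\Phi\to0$. If $c_j=\sum_mb_{j,m}U^m$ is the Fourier expansion, then
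\[
\|c_ja-ac_j\|_\Phi^2=\sum_m\|\sigma_m^\vphi(a)-a\|_\vphi^2\,\|b_{j,m}\|_\chi^2\ge\kappa^2\|c_j-\E_B(c_j)\|_\Phi^2.
\]
This proves (\ref{eqn:gap}). Applied to constant sequences it gives $P'\cap M=B$, so $\cZ(M)\subset\cZ(B)^\alpha=\C$.

The automorphism $\gamma:=\Ad(U^*)\circ\sigma_1^\Phi$ represents $\bar\sigma_1$, preserves $\Phi$, fixes $P$, and restricts to $\alpha$ on $B$. Suppose $\bar\sigma_{n_j}\to1$ for some integers $n_j$, and choose unitaries $w_j\in M$ with $\Ad(w_j)\circ\gamma^{n_j}\to\id$. Then $\|w_jx\xi_\Phi-x\xi_\Phi w_j\|\to0$ for all $x\in P$. So $(w_j)$ defines a unitary $w\in M_{\Phi,\omega}$ for any free ultrafilter $\omega$, and (\ref{eqn:gap}) applies. The projection onto $L^2(B)$ sends $w_j\xi_\Phi$ to $\E_B(w_j)\xi_\Phi$ and $\xi_\Phi w_j$ to $\xi_\Phi\E_B(w_j)$. Hence $w$ lies in $B_{\chi,\omega}$, and it is represented by unitaries $v_j\in B$. Along $\omega$ we then have $v_jw_j^*\to1$ $*$-strongly, and so $\Ad(v_j)\circ\gamma^{n_j}\to\id$. Restricting to $B$ and varying $\omega$, we conclude that $\alpha^{n_j}\to1$ in $\cOut(B)$.

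Thus $\bar\sigma_n\mapsto\alpha^n$ is a well-defined continuous homomorphism from $\bar\sigma(\Z)$ to the Polish group $\cOut(B)$. It extends continuously to the closure of $\bar\sigma(\Z)$, which is compact if $K(M)$ is.
\end{proof}

\begin{thm}[{Theorem~\ref{D}}]\label{thm:examples}
\leavevmode
\begin{enumerate}[label=(\alph*)]
\item There are index two inclusions $N\subset M\subset M_1$ of type $\III_1$ factors such that $N$ and $M_1$ admit almost periodic states, while neither $M$ nor $M\ot R$ admits an almost periodic weight.
\item There is a factor $M$ such that $M\ot R_\infty$ admits an almost periodic state and $M\ot R$ does not.
\end{enumerate}
\end{thm}
\begin{proof}
(a): Let $X$ be the dyadic odometer and let $Y=X\times\Z/2\Z$ be the Thue--Morse system. This is an ergodic skew product over $X$ that does not have discrete spectrum \cite{Kea68}. Put $N:=P_X$ and $M:=P_Y$.

By Lemma~\ref{lem:twist}, $N$ has an extremal almost periodic state with dense point spectrum, and so it is a type $\III_1$ factor. The powers of the transformation of $Y$ are not precompact in $\Aut(L^\infty(Y))=\cOut(L^\infty(Y))$. So by Proposition~\ref{prop:rigidity}, $M$ is a factor and $K(M)$ is not compact. Theorem~\ref{thm:stable} shows that neither $M$ nor $M\ot R$ has an almost periodic weight. In particular $M$ is type $\III_1$.

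Translation in the second coordinate of $Y$ extends to an automorphism of $M$ of order two, whose fixed point algebra is $N$. For the associated conditional expectation, the constant function $1$ and the function $(x,i)\mapsto(-1)^i$ form a Pimsner--Popa orthogonal basis of unitaries. Hence $N\subset M$ has index two. Its basic construction $M_1$ contains $M$ with index two and is isomorphic to $N\otimes M_2(\C)$, so it has an almost periodic state.

\medskip\noindent(b): Let $Q$ be the crossed product of $R_\infty$ by a modular automorphism $\sigma_1$. This is an injective factor, and the dual action $(\hat\sigma_z)_{z\in\T}$ preserves the dual state $\chi_0$. By (\ref{eqn:core}), the center of $c(Q)$ is $L(\Z)=L^\infty(\T)$, and the canonical extension of $\hat\sigma_z$ multiplies its generator by $z^{\pm1}$, the sign depending on conventions.

Let $S$ be an irrational rotation of $\T$. Put $B:=Q\ot L^\infty(\T)$, with the product $\chi$ of $\chi_0$ and Haar measure, and let $\alpha:=\alpha_a$ for $a(z):=\hat\sigma_z$ (see Section~\ref{sec:hyperfinite}). On $\cZ(c(B))=L^\infty(\T^2)$, the automorphism $\alpha$ induces the skew product $(z,z')\mapsto(Sz,z^{\pm1}z')$. Its powers send the function $z'$ to pairwise orthogonal functions, so they are not precompact. The Connes--Takesaki module $\Aut(B)\to\Aut(\cZ(c(B)))$ is continuous and trivial on inner automorphisms, so it factors through $\cOut(B)$. By Proposition~\ref{prop:rigidity} and Theorem~\ref{thm:stable}, $M:=M(\alpha)$ is a factor and $M\ot R$ has no almost periodic state.

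On the other hand $Q\ot R_\infty\cong R_\infty$, and every automorphism of $R_\infty$ is approximately inner \cite{KST92}. So Lemma~\ref{lem:untwist} applies to the automorphism $(\sigma_1^\chi\circ\alpha^{-1})\otimes\id$ of $B\ot R_\infty\cong L^\infty(\T,R_\infty)$, which covers the rotation $S^{-1}$. It gives $M\ot R_\infty\cong P_{\T}\ot R_\infty$, where $P_\T$ is built from $S^{-1}$ as in Section~\ref{sec:twist}. The algebra $P_\T$ has an almost periodic state by Lemma~\ref{lem:twist}, and so does $R_\infty$. Their tensor product is an almost periodic state on $M\ot R_\infty$.
\end{proof}

\end{document}
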